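\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Num}{\operatorname{Num}}
\newcommand{\GL}{\operatorname{GL}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\om}{\omega}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}

\title{Admissible subcategories on unnodal Enriques surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

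\begin{document}
\maketitle

\begin{abstract}
We classify the admissible subcategories of the derived category of a complex Enriques surface
with no smooth rational curves. Each of them is generated by pairwise orthogonal exceptional objects,
or is the orthogonal to such a collection. In particular, these surfaces carry no phantom or
quasi-phantom categories. The proof minimizes the mass of an object over the space of Bridgeland
stability conditions. At a minimum the Hodge index theorem makes a certain pairing of
Harder--Narasimhan filtrations negative, while the vanishing of $\Ext$-groups makes it nonnegative.
Most of the work goes into proving the second assertion at the boundary of the space of stability conditions.
\end{abstract}

2020 \textit{Mathematics Subject Classification.} Primary 14F08; Secondary 14J28, 18G80.

\section{Introduction}

\subsection{Semiorthogonal decompositions of Enriques surfaces}

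Let $Y$ be a smooth complex projective variety. A nonzero admissible subcategory $\cA\subset D^b(Y)$ is a
{\it quasi-phantom} if $HH_*(\cA)=0$ and $K_0(\cA)$ is finite, and a {\it phantom} if moreover $K_0(\cA)=0$.
Such subcategories were once expected not to exist \cite{Kuz}. Phantoms were then found on products of surfaces
\cite{GO}, on Barlow surfaces \cite{BBKS}, on Dolgachev surfaces \cite{CL} and on rational surfaces
\cite{Krah,MXY}. This raises the question of which surfaces carry them.
Pirozhkov \cite{Pir} classified the admissible subcategories of $D^b(\mathbb P^2)$,
and Borisov and Kemboi \cite{BK} excluded phantoms on certain special blowups.

The above examples cover the Kodaira dimensions $2$, $1$ and $-\infty$.
Among minimal surfaces of Kodaira dimension $0$, the K3, abelian and bielliptic surfaces have no nontrivial
semiorthogonal decompositions (see \cite{KO}). This leaves the Enriques surfaces, which have many.
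Every line bundle on an Enriques surface is exceptional, and a general Enriques surface carries ten pairwise orthogonal line
bundles \cite{Zube}, whose orthogonal determines the surface \cite{LNSZ}.
Vial \cite{Vial} proved that there is no numerically exceptional collection of maximal length.
This rules out the usual construction of phantoms, but not their existence.
As far as we know, the question was not decided for any Enriques surface.

An Enriques surface is {\it unnodal} if it contains no smooth rational curve. Such surfaces form
a dense Zariski open subset of the moduli space. We call $L_1,\ldots,L_k$ an {\it orthogonal exceptional collection} if
$\Ext^*(L_i,L_i)=\C$ and $\Ext^*(L_i,L_j)=0$ for all $i\neq j$. We allow $k=0$.

\begin{thm}\label{main-thm}
Let $Y$ be an unnodal complex Enriques surface and let $\cA\subset D^b(Y)$ be an admissible subcategory.
Then there is an orthogonal exceptional collection $L_1,\ldots,L_k$, with $0\le k\le 10$, such that
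$$\cA=\langle L_1,\ldots,L_k\rangle \quad\text{or}\quad \cA=\langle L_1,\ldots,L_k\rangle^\perp .$$
\end{thm}

\begin{cor}\label{main-cor}
Let $Y$ be an unnodal complex Enriques surface.

\noindent
(i) The category $D^b(Y)$ contains no phantoms and no quasi-phantoms.

\noindent
(ii) Every exceptional collection in $D^b(Y)$ is orthogonal.

\noindent
(iii) A semiorthogonal decomposition of $D^b(Y)$ has at most $11$ nonzero components.

\noindent
(iv) There are semiorthogonal decompositions of $D^b(Y)$ into $9$ and into $11$ indecomposable components.
Thus, the Jordan--H\"older property fails.
\end{cor}

Our argument does not cover Enriques surfaces that contain a smooth rational curve.

\subsection{Orthogonals of objects with many numerical classes}

Theorem \ref{main-thm} follows from a statement in which admissibility plays no role.
Let $N$ be the numerical Grothendieck group of $Y$ and let $\om$ be the canonical bundle.
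The Euler form $\chi$ on $N$ is symmetric, and by the Hodge index theorem it has signature $(10,2)$.

\begin{thm}\label{orth-thm}
Let $Y$ be an unnodal complex Enriques surface. Let $F=F_1\oplus\ldots\oplus F_n$ be an object of $D^b(Y)$ such that
the span of the classes of the $F_j$ in $N_\R$ contains a negative definite plane.
If $E\in D^b(Y)$ and $\Ext^*(E,F)=0$, then there is an orthogonal exceptional collection $L_1,\ldots,L_k$ such that
$E$ lies in the triangulated subcategory generated by
$$L_1,\ L_1\ot\om,\ \ldots,\ L_k,\ L_k\ot\om .$$
\end{thm}

\subsection{Outline of the proof}

For a stability condition $\sigma$ with central charge $Z$ and phase function $\phi$ we set
\begin{equation}\label{Q-eq}
Q_\sigma(E,F)=\sum_{A,B}\chi(A,B)\cos\pi\bigl(\phi(B)-\phi(A)\bigr),
\end{equation}
where $A$ and $B$ run over the stable factors of $E$ and $F$.
If $\Ext^*(E,F)=0$ then the groups $\Ext^*(A,B)$ must cancel in a spectral sequence, and this forces
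$Q_\sigma(E,F)\ge 0$ (Lemma \ref{pos-lem}). This observation is a variant of Mukai's lemma \cite[Sec.\ 2]{Muk}.

On the other hand, the vector $\sum_B e^{-i\pi\phi(B)}[B]$ is the differential of the mass of $F$.
Suppose the mass of $F$ attains its minimum at $\sigma$, among suitably normalized stability conditions.
Then the real and imaginary parts of this vector lie in the negative definite plane $(\ker Z)^\perp$, and we get
$$Q_\sigma(E,F)=-\sum_{A,B}|Z(A)|\,|Z(B)|\cos^2\pi\bigl(\phi(B)-\phi(A)\bigr).$$
Under the assumption of Theorem \ref{orth-thm} this is negative unless $E=0$.
The idea of simplifying an object by moving through the space of stability conditions is due to Bayer and Bridgeland \cite{BB},
who use the width of the Harder--Narasimhan filtration instead of the mass; see also \cite{BDL}.

In general the infimum is only approached at the boundary, where the central charges of some orthogonal exceptional
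objects $L_1,\ldots,L_k$ tend to zero. There the above formula holds in the limit for the part $Q^\circ_\sigma$ of $Q_\sigma$ obtained by
projecting all classes orthogonally to the $[L_l]$. So we need a lower bound for $Q^\circ_\sigma$.
We get it by counting the cancellations that come from morphisms factoring through $L_l$ and $L_l\ot\om$
(Proposition \ref{refined-prop}). The bound depends on the direction in which we approach the boundary,
and Brouwer's fixed point theorem gives a direction in which it is nonnegative in the limit.
It follows that all stable factors of $E$ are shifts of the $L_l$ and $L_l\ot\om$.

In Section \ref{prelim-sec} we collect the facts about stability conditions that we use.
In Section \ref{bar-sec} we study the cancellations between the groups $\Ext^*(A,B)$.
Section \ref{boundary-sec} contains the analysis near the boundary, and Section \ref{proof-sec} the proofs of the theorems.
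The Appendix proves a lattice statement, which is the only place where we use that $Y$ is unnodal.

\medskip
\noindent
{\it Conventions}. From now on $Y$ is an unnodal complex Enriques surface, $p:X\to Y$ is its K3 cover, and $\iota$ is the
covering involution. Stability conditions are those of \cite{Br1}, and HN stands for Harder--Narasimhan.
The {\it stable factors} of an object $G$ are the Jordan--H\"older factors of its HN factors, counted with multiplicity.
The {\it mass} is $m_\sigma(G)=\sum_A|Z(A)|$, the sum over the stable factors.
For a real number $x$ we write $x_+=\max(x,0)$.

\section{Preliminaries}\label{prelim-sec}

\subsection{The numerical Grothendieck group}

The Mukai vector identifies $N$ with the group of triples $v=(r,c,s/2)$, where $c\in\Num(Y)$ and $r\equiv s \bmod 2$.
One has $\chi(v,v)=rs-c^2$. Thus, $N$ is an odd unimodular lattice of signature $(10,2)$.
We call $e\in N$ a {\it root} if $\chi(e,e)=1$. Roots have odd rank.

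Let $N(X)$ be the algebraic Mukai lattice of $X$, with the Mukai pairing. The map $p^*$ identifies $N_\R$ with
$N(X)_\R^\iota$, and $(p^*v,p^*v')=-2\chi(v,v')$. The next lemma is proved in the Appendix.

\begin{lem}\label{lattice-lem}
Let $\delta\in N(X)$ and $\delta^2=-2$. Then $(\delta,\iota^*\delta)\neq 0$. If $\delta$ and $\iota^*\delta$ lie in a negative
definite subspace, then $\delta=p^*e$ for a root $e$.
\end{lem}

We write a homomorphism $Z:N\to\C$ as $\chi(z_1+iz_2,\cdot)$ with $z_1,z_2\in N_\R$.
The set of those $Z$ for which $z_1,z_2$ span a negative definite plane has two components.
Let $\Omega^+$ be the one containing the central charges of the large volume stability conditions, and let
$\Omega\subset\Omega^+$ consist of the $Z$ that do not vanish on any root.
We call $Z\in\Omega^+$ {\it normalized} if $z_1$ and $z_2$ are orthogonal and have square $-1$. In this case
\begin{equation}\label{hodge-eq}
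\chi(v,v')=\chi(v_{\ker},v'_{\ker})-\Re\bigl(\overline{Z(v)}Z(v')\bigr),
\end{equation}
where $v_{\ker}$ is the orthogonal projection of $v$ to the positive definite subspace $\ker Z\subset N_\R$.

\subsection{Stability conditions}

\begin{prop}\label{stab-prop}
There is a covering $\Sigma\to\Omega$ whose points over $Z$ are stability conditions on $D^b(Y)$ with central charge $Z$,
with the following properties.

\noindent
(i) The set $\Sigma$ is preserved by the universal cover of $\GL_2^+(\R)$. Jordan--H\"older filtrations exist.
The slicings and the masses of objects vary continuously on $\Sigma$.

\noindent
(ii) Tensoring with $\om$ preserves semistability and phases.

\noindent
(iii) Every stable object $A$ satisfies $\chi(A,A)\le 1$.

\noindent
(iv) For every root $e$ and every $\sigma\in\Sigma$ there is a semistable object of class $2e$.
\end{prop}

\begin{proof}
We use three known results.
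By \cite[Thm.\ 1.1]{Br2}, the distinguished component $\operatorname{Stab}^\dagger(X)$ is a covering of a component of the set of
vectors in $N(X)_\C$ whose real and imaginary parts span a positive plane that is not orthogonal to any $(-2)$-class.
By \cite[Thm.\ 2.15]{BM}, every $(-2)$-class is the class of a semistable object for generic, and hence for all, points
of $\operatorname{Stab}^\dagger(X)$.
By \cite[Sec.\ 2]{MMS} or \cite[Sec.\ 2.2]{Pol}, an $\iota$-invariant stability condition with central charge $Z_X$ induces one on
$D^b(Y)$ with central charge $Z_X\circ p^*$, for which $G$ is semistable of phase $\phi$ if and only if $p^*G$ is.

By Lemma \ref{lattice-lem}, the $\iota$-invariant part of the base of the above covering is $\Omega$.
Let $\Sigma$ be the component of its preimage that contains a large volume stability condition for an ample class pulled back from $Y$.
This point is $\iota$-invariant, so all points of $\Sigma$ are, by the uniqueness of path lifting.
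We regard them as stability conditions on $Y$. Then (i) and (ii) are clear.
For (iv), take $p_*V$, where $V$ is semistable of class $p^*e$.

If $A$ is stable, then $\chi(A,A)=1-\dim\Ext^1(A,A)+\dim\Hom(A,A\ot\om)$.
So (iii) can fail only if $A\simeq A\ot\om$ and $\Ext^1(A,A)=0$.
In that case $\Ext^1(p^*A,p^*A)=0$ and $\End(p^*A)=\C\times\C$, with $\iota$ exchanging the factors.
Hence $p^*A=V\oplus\iota^*V$, where $V$ is spherical and $\Ext^*(V,\iota^*V)=0$. This contradicts Lemma \ref{lattice-lem}.
\end{proof}

The mass is a convex function of the central charge, in the following sense.

\begin{lem}\label{convex-lem}
Suppose $\sigma,\sigma'\in\Sigma$ are joined by a path lying over the straight segment from $Z$ to $Z'$. Then
$$m_{\sigma'}(G)\ge\sum_A\Re\bigl(e^{-i\pi\phi(A)}Z'(A)\bigr),$$
where $A$ runs over the $\sigma$-stable factors of $G$ and $\phi$ is the phase for $\sigma$.
\end{lem}

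\begin{proof}
If $\sigma'$ is close to $\sigma$, then the $\sigma'$-HN filtration of $G$ refines the $\sigma$-HN filtration, and the
assertion follows from the triangle inequality. For $\sigma'=\sigma$ it is an equality.
Thus, the mass is a continuous function on the segment that has a local supporting affine function at every point.
Such a function is convex, and its local supporting functions are global ones.
\end{proof}

\section{Cancellation of $\Ext$-groups}\label{bar-sec}

In this section we fix $\sigma\in\Sigma$.

\subsection{Bars and survivors}\label{bars-subsec}

If $A$ and $B$ are semistable, we assign to $\Ext^n(A,B)$ the {\it weight} $n+\phi(B)-\phi(A)$.
By Serre duality and Proposition \ref{stab-prop}(ii), this group vanishes unless its weight is in $[0,2]$.

Fix a dg-enhancement of $D^b(Y)$. We represent each object by a twisted complex on the sum of its HN factors, with a twisting
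differential that strictly increases the phase. Then $\Ext^*(G,G')$ is computed by the complex
$$C(G,G')=\bigoplus_{A,B}\Hom^\bullet(A,B),$$
where $A$ and $B$ run over the HN factors of $G$ and $G'$. We denote its differential by $D$.
We give the summand $\Hom^\bullet(A,B)$ the {\it level} $\phi(B)-\phi(A)$.
The summands of level $>\ell$ form a subcomplex $C_{>\ell}$, and the associated graded complex has
cohomology $\bigoplus\Ext^*(A,B)$. Levels add under composition.
The {\it leading term} of an element $a$ of degree $n$ is its nonzero component of lowest level $\ell$,
and the weight of $a$ is $x(a)=n+\ell$.

By homological perturbation and the normal form for filtered complexes \cite{Bar}, we can choose finitely many
homogeneous elements $a\in C(G,G')$, called {\it generators}, with two properties.
First, either $Da=0$ or the leading term of $Da$ has higher level than that of $a$.
Second, the classes of the leading terms of the $a$ and of the nonzero $Da$ form a basis of $\bigoplus\Ext^*(A,B)$.

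If $Da\neq0$, we attach to $a$ the nonempty interval
$$I(a)=[\,x(a),\,x(Da)-1\,)\subset[0,1),$$
which we call a {\it bar}. If $Da=0$, we call $a$ a {\it survivor} and set $I(a)=[x(a),\infty)$.
The survivors give a basis of $\Ext^*(G,G')$ adapted to the induced filtration. For $t<1$ we set
$$K_{G,G'}(t)=\#\{a : t\in I(a)\}.$$
This function vanishes for $t<0$. Since all nonzero $Da$ have weight $>1$, we have
\begin{equation}\label{K-eq}
K_{G,G'}(t)=\sum_n\dim H^n\bigl(C(G,G')/C_{>t-n}\bigr).
\end{equation}

\begin{lem}\label{pos-lem}
If $\Ext^*(G,G')=0$, then
$$Q_\sigma(G,G')=\pi\int_0^1K_{G,G'}(y)\sin(\pi y)\,dy.$$
In particular, $Q_\sigma(G,G')\ge0$.
\end{lem}

\begin{proof}
By \eqref{Q-eq}, $Q_\sigma(G,G')$ is the sum of $\cos\pi x$ over the weights $x$ of a basis of $\bigoplus\Ext^*(A,B)$.
There are no survivors, and a bar $[x,x')$ contributes
$\cos\pi x-\cos\pi x'=\pi\int_x^{x'}\sin(\pi y)\,dy$.
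\end{proof}

\subsection{The case of a semistable target}\label{target-subsec}

Let $L$ be semistable of phase $\theta$, and consider the generators of $C(G,L)$.
For $0<t<1$ let $\beta(t)$ be the number of bars containing $t$.
Let $n_0(t)$, $n_1(t)$ and $n_2(t)$ be the numbers of survivors with weights in
$$[0,t],\qquad (t,1+t],\qquad (1+t,2],$$
respectively. Finally, set $\nu(t)=\sum_A\chi(A,L)$, where $A$ runs over the stable factors of $G$, each shifted so that its
phase lies in $[\theta-t,\theta-t+1)$. The function $\nu$ does not change if we replace $L$ by $L\ot\om$.

\begin{lem}\label{count-lem}
(i) For all but finitely many $t\in(0,1)$ one has
$$\nu=2\beta+n_0-n_1+n_2,\qquad K_{G,L}(t)=\beta+n_0,\qquad K_{L\ot\om,G}(1-t)=\beta+n_2,$$
where $\nu$, $\beta$ and $n_i$ are evaluated at $t$.

\noindent
(ii) For every real $s$ one has
$$\sum_A\chi(A,L)\cos\pi\bigl(\theta+s-\phi(A)\bigr)=\frac{\pi}{2}\int_0^1\nu(t)\sin\pi(t+s)\,dt .$$

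\noindent
(iii) The weights of the survivors depend continuously on $\sigma$ as long as $L$ stays semistable.
\end{lem}

\begin{proof}
(i) The number $\nu(t)$ counts the basis elements of $\bigoplus\Ext^*(A,L)$, with the sign $-1$ for weights in $(t,1+t]$
and $+1$ for all other weights. A bar contributes $2$ to this count if it contains $t$, and $0$ otherwise.
This gives the first formula. The second holds by definition.

Let $G_{>c}\to G$ be the part of $G$ with phases $>c$. The filtration on $\Ext^*(G,L)$ consists of the kernels of the
maps to $\Ext^*(G_{>c},L)$. The filtration on $\Ext^*(L\ot\om,G)$ consists of the images of $\Ext^*(L\ot\om,G_{>c})$.
These subspaces are the annihilators of each other under Serre duality. So the substitution $x\mapsto2-x$ takes the weights of the survivors
for $(G,L)$ to those for $(L\ot\om,G)$. The same holds for the weights of all basis elements.
By the signed count above, the number of bars for $(L\ot\om,G)$ containing $1-t$ is therefore $\beta(t)$. The third formula follows.

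(ii) Both sides are additive in $A$ and invariant under shifts of $A$, so we can assume that $x=\theta-\phi(A)\in[0,1)$.
Then the assertion is the identity
$\frac\pi2\int_0^1\operatorname{sgn}(t-x)\sin\pi(t+s)\,dt=\cos\pi(x+s)$.

(iii) If two slicings are at distance less than $\gamma$, then the kernel described in (i), taken at $c$ for one of them,
is contained in the kernel taken at $c+\gamma$ for the other.
\end{proof}

\section{Stability conditions near the boundary}\label{boundary-sec}

\subsection{Light and heavy objects}\label{light-subsec}

Fix a normalized $Z_*\in\Omega^+$, not necessarily in $\Omega$. Since $\ker Z_*$ is positive definite, the roots in it are
$\pm e_1,\ldots,\pm e_k$ for an orthonormal system $e_1,\ldots,e_k$. For $v\in N_\R$ we set
$$v^\circ=v-\sum_l\chi(v,e_l)e_l .$$
For $u\in\ker Z_*\ot\C$ let $Z_u=Z_*+\chi(u,\cdot)$.

Call a class $v\in N$ {\it heavy} if $\chi(v,v)\le1$ and $Z_*(v)\neq0$.
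By \eqref{hodge-eq}, such a class satisfies $\chi(v_{\ker},v_{\ker})\le1+|Z_*(v)|^2$.
So there are only finitely many heavy classes with $|Z_*(v)|$ below a given bound, and there are constants $c_0,C_0>0$ such that
\begin{equation}\label{heavy-eq}
|Z_*(v)|\ge c_0,\qquad |Z_u(v)-Z_*(v)|\le C_0\,|u|\,|Z_*(v)|
\end{equation}
for all heavy $v$. By Proposition \ref{stab-prop}(iii), the class of a stable object is either heavy or one of the $\pm e_l$.
We call the object {\it heavy} or {\it light} accordingly.

Let $\eps>0$ be small; in particular, $\eps<1/2$, $\eps<c_0/4$ and $C_0\eps<1/10$.
If $|u|<\eps$ and $\chi(u,e_l)\neq0$ for all $l$, then $Z_u\in\Omega$.
Let $U$ be a connected component of the preimage in $\Sigma$ of the set of these $Z_u$.
At the points of $U$ every heavy object has mass at least $c_0/2$.

\begin{lem}\label{light-lem}
There is an orthogonal exceptional collection $L_1,\ldots,L_k$ with $[L_l]=e_l$ such that, at every point of $U$,
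the light objects are exactly the shifts of
$$L_l^+=L_l\quad\text{and}\quad L_l^-=L_l\ot\om .$$
\end{lem}

\begin{proof}
A semistable object of class $2e_l$ has mass less than $2\eps$, so its stable factors are light.
They have the same phase, so the classes $e_j$ and $-e_j$ cannot both occur. Hence they all have class $e_l$.
Thus, Proposition \ref{stab-prop}(iv) gives a stable object $L_l$ of class $e_l$ at one point of $U$.
The same argument shows that $L_l$ is stable at any point of $U$ where it has mass less than $2\eps$ and its HN phases differ by less than $1$.
So the locus where it is stable is open and closed, and equals $U$.

Since the rank of $L_l$ is odd, the determinants of $L_l$ and $L_l\ot\om$ differ. Hence $\Hom(L_l,L_l\ot\om)=0$, and
$\chi(L_l,L_l)=1$ implies that $L_l$ is exceptional. If $A$ is stable with the same class and phase as $L_l$, then
$\chi(A,L_l)=1$. So $\Hom(A,L_l)$ or $\Hom(L_l\ot\om,A)$ is nonzero, and $A\simeq L_l^\pm$.

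Finally, by moving in $U$ we can make the phases of $L_j$ and $L_l$, for $j\neq l$, as far apart as we like.
Since weights lie in $[0,2]$, this forces $\Ext^*(L_j,L_l)=0$.
\end{proof}

By Serre duality, $\Ext^*(L_l^\pm,L_l^\mp)=\C[-2]$, and all $\Ext$-groups between $L_j^\pm$ and $L_l^\pm$ vanish for $j\neq l$
and any signs. Let $\theta_l\in\R$ be the phase of $L_l$ and $r_l>0$ its mass. Then
$$u=u^\circ+\sum_lr_le^{i\pi\theta_l}e_l,$$
where $u^\circ$ is orthogonal to all $e_l$. Since the $\theta_l$ are single-valued on $U$, the set $U$ is the universal cover of its image, and
$(u^\circ,r,\theta)$ are global coordinates on it.
For an object $G$, with stable factors $A$, we set
$$\mu_l(G)+i\mu'_l(G)=\sum_A\chi(e_l,A)\,e^{i\pi(\phi(A)-\theta_l)},\qquad \mu_l(G),\mu'_l(G)\in\R .$$

\subsection{Bounds for the stable factors}

For a heavy object $A$ let $\phi_*(A)$ be the real number nearest to $\phi(A)$ such that $Z_*(A)\in\R_{>0}e^{i\pi\phi_*(A)}$.
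We call it the {\it limit phase}. By \eqref{heavy-eq}, $\phi(A)-\phi_*(A)=O(|u|)$ uniformly in $A$.
For $\sigma\in U$, the {\it heavy type} of an object $G$ is the function
$$\R\to N_\R:\ \psi\mapsto\sum_{\phi_*(A)=\psi}[A]^\circ,$$
where $A$ runs over the heavy stable factors of $G$. It determines the set of their limit phases, as well as the sums
$$m_*(G)=\sum_A|Z_*(A)|,\qquad w_*(G)=\sum_Ae^{-i\pi\phi_*(A)}[A]^\circ$$
over these factors. We say that $G$ is {\it controlled} if its heavy type is constant on $U$.

\begin{lem}\label{type-lem}
For every $M$ there is $\eps(M)>0$ with the following property.
If $\eps\le\eps(M)$ and $m_*(G)\le M$ at one point of $U$, then $G$ is controlled.
\end{lem}

\begin{proof}
Choose $0<\gamma<1/10$ so that the possible limit phases of heavy classes with $|Z_*(v)|\le2M$ are either equal or more than $4\gamma$ apart.
Choose $\eps(M)$ so that $|\phi(A)-\phi_*(A)|<\gamma$ for all heavy $A$.

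Let $\sigma\in U$ and let $\sigma'$ be sufficiently close to $\sigma$. The $\sigma'$-HN filtration of $G$ refines the $\sigma$-HN filtration.
Let $H$ be a $\sigma$-HN factor, of phase $\psi$. For both $\sigma$ and $\sigma'$, the heavy stable factors of $H$ have
limit phases within $2\gamma$ of $\psi$, and their values of $Z_*$ add up to $Z_*(H)$. So for both we have
$$|Z_*(H)|\le m_*(H)\le2|Z_*(H)|.$$
Suppose that $m_*(G)\le M$ at one of the two points. Then $m_*(H)\le2M$ at both. By the choice of $\gamma$, all limit phases that occur for $H$,
at either point, coincide. Hence the heavy type of $H$ at both points takes the value $[H]^\circ$ at this common phase and vanishes elsewhere.
It follows that the locus where $G$ has a given heavy type with $m_*(G)\le M$ is open and closed in $U$.
\end{proof}

\begin{lem}\label{bound-lem}
Let $G$ be controlled. Fix $u^\circ$ with $|u^\circ|<\eps$, and fix $\Theta>0$. There is a constant $C$ such that, for $|\theta_l|\le\Theta$
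and all sufficiently small $r_1,\ldots,r_k$, the object $G$ has at most $C$ stable factors, and their classes lie in a fixed finite set.
\end{lem}

\begin{proof}
The heavy factors are bounded in this way because $m_*(G)$ is fixed.
Let $d_l$ be the number of stable factors with class $\pm e_l$. Each of them contributes $1$ to $\mu_l(G)$ and $0$ to the other $\mu_j(G)$.
So $\mu_l(G)-d_l$ is bounded. Fix a small $R>0$, assume that $r_l\le R/2$ for all $l$, and let $\sigma'$ be the point with the same $u^\circ$ and $\theta$
and with all $r_l$ replaced by $R$. Lemma \ref{convex-lem} gives
$$m_{\sigma'}(G)\ge m_\sigma(G)+\sum_l(R-r_l)\mu_l(G).$$
The left-hand side is bounded, since $\sigma'$ stays in a compact set. Hence the $d_l$ are bounded.
\end{proof}

\subsection{Morphisms factoring through light objects}\label{product-subsec}

For the rest of Section \ref{boundary-sec} we take $u^\circ=0$ and $|\theta_l|\le\Theta$, with $\Theta$ fixed, and we let $r=(r_1,\ldots,r_k)$ tend to $0$.
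All estimates are uniform in $\theta$. If $G$ is controlled and $L=L_l^\pm$, then by Lemmas \ref{bound-lem} and \ref{count-lem}(i)
the functions $K_{G,L}$ and $K_{L,G}$ on $[0,1)$ are uniformly bounded.

For step functions $f,g$ vanishing on $(-\infty,0)$, the derivative of their convolution is
$$(f*g)'(y)=\int f(y-s)\,dg(s)$$
for almost all $y$. It is nonnegative if one of the functions is nonnegative and the other is nondecreasing on $(-\infty,y]$.

\begin{lem}\label{product-lem}
Let $G$ and $G'$ be controlled and let $0<\eta<1$. If $r$ is small enough, then for almost all $y\in(0,1-\eta)$ one has
$$K_{G,G'}(y)\ge\sum_L(K_{G,L}*K_{L,G'})'(y),$$
where $L$ runs over the $2k$ objects $L_l^\pm$.
\end{lem}

\begin{proof}
Let $A$ and $B$ be shifts of HN factors of $G$ and $G'$ with $0\le\phi(B)-\phi(A)\le1-\eta$.
Let $\cL$ be the set of light objects with phases in $[\phi(A),\phi(B)]$. We claim that the composition map
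\begin{equation}\label{inj-eq}
\bigoplus_{L\in\cL}\Hom(A,L)\ot\Hom(L,B)\to\Hom(A,B)
\end{equation}
is injective.

We work in the heart consisting of the objects with phases in $(c,c+1]$, where $c=\phi(A)-\eta/2$. Consider the canonical maps
$$A\to W=\bigoplus_{L\in\cL}\Hom(A,L)^*\ot L,\qquad W'=\bigoplus_{L\in\cL}\Hom(L,B)\ot L\to B .$$
The multiplicities here are bounded by values of the functions $K_{G,L}$ and $K_{L,G'}$. So the masses of $W$ and $W'$ are $O(|r|)$.
Let $J$ be the image of $A\to W$. It is a quotient of $A$ and a subobject of $W$, so its phases lie in $[\phi(A),\phi(B)]$.
The function $\Im(e^{-i\pi c}Z)$ is additive and nonnegative on the heart. Therefore,
$$m_\sigma(J)\sin(\pi\eta/2)\le m_\sigma(W).$$
For small $r$ this shows that all stable factors of $J$ are in $\cL$.
There are no extensions between objects of $\cL$, and no morphisms between distinct ones. So $J$ is a direct summand of $W$,
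and $J=W$ by the definition of $W$. In the same way $W'\to B$ is injective.
Hence $\Hom(W,W')\to\Hom(A,B)$ is injective, which is our claim.

Now let $a$ be a generator of $C(G,L)$ and $b$ a generator of $C(L,G')$. Suppose that
\begin{equation}\label{rise-eq}
x(a)+x(b)\le y<x(a)+x(b)+\min\bigl(|I(a)|,|I(b)|\bigr).
\end{equation}
Let $n$ be the degree of $ba$. By the second inequality and the Leibniz rule, $ba$ is a cocycle in $C(G,G')/C_{>y-n}$.
By the first inequality and \eqref{inj-eq}, the leading terms of all such cocycles, for all $L$, are linearly independent in the
cohomology of the associated graded complex. This graded complex has no cohomology in degree $n-1$, since the weights there would be at most $y-1<0$.
So the cocycles $ba$ have linearly independent classes.

By \eqref{K-eq}, $K_{G,G'}(y)$ is at least the number of triples $(L,a,b)$ satisfying \eqref{rise-eq}.
Finally, the convolution of the indicator functions of $I(a)$ and $I(b)$ has derivative $1$ on the interval \eqref{rise-eq}
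and nonpositive derivative elsewhere.
\end{proof}

\subsection{The refined inequality}\label{refined-subsec}

Let $E$ be controlled and fix $l$. We apply Section \ref{target-subsec} to the pairs $(E,L_l^+)$ and $(E,L_l^-)$. This gives functions
$\beta^\pm$ and $n_i^\pm$, and a common function $\nu$. Set $n_i=n_i^++n_i^-$. The sum
$$n=n_0+n_1+n_2=\dim\Ext^*(E,L_l^+\oplus L_l^-)$$
is a constant. Define a function on $(0,1)$ and two numbers by
\begin{equation}\label{rho-eq}
\rho_l=\frac12\Bigl(n_1-\max\bigl(|n_0-n_2|,\ |n_1^+-n_1^-|\bigr)\Bigr),
\end{equation}
$$a_l=\frac\pi2\int_0^1\rho_l(t)\sin(\pi t)\,dt,\qquad b_l=\frac\pi2\int_0^1\rho_l(t)\cos(\pi t)\,dt .$$
Let $Q^\circ_\sigma(E,F)$ be the sum \eqref{Q-eq} with $\chi(A,B)$ replaced by $\chi([A]^\circ,[B]^\circ)$.
Only heavy factors contribute to it.

\begin{prop}\label{refined-prop}
Let $E$ and $F$ be controlled, with $\Ext^*(E,F)=0$. Then
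$$Q^\circ_\sigma(E,F)\ge\sum_l\bigl(a_l\,\mu_l(F)+b_l\,\mu'_l(F)\bigr)-o(1)\qquad\text{as } r\to0 .$$
\end{prop}

\begin{proof}
We ignore finite sets of values of $t$, and we omit the index $l$ while it is fixed. By Lemma \ref{count-lem}(i),
$$f^\pm(t):=K_{E,L^\pm}(t)=\beta^\pm+n_0^\pm,\qquad g^\pm(t):=K_{L^\pm,E}(1-t)=\beta^\mp+n_2^\mp .$$
Substituting $2\beta^\pm=\nu-n_0^\pm+n_1^\pm-n_2^\pm$ we get
\begin{equation}\label{diff-eq}
2(f^\pm-g^\pm)=(n_0^\pm+n_1^\pm-n_2^\pm)+(n_0^\mp-n_1^\mp-n_2^\mp)=(n_0-n_2)\pm(n_1^+-n_1^-).
\end{equation}
Both brackets in the middle expression are nondecreasing in $t$. Set
$$P^\pm=\min(f^\pm,g^\pm)\ge0 .$$
Then $f^\pm-P^\pm$ is nonnegative and nondecreasing, while $g^\pm-P^\pm$ is nonnegative and nonincreasing.
We also have $2\nu=f^++g^++f^-+g^--n_1$. Together with \eqref{diff-eq} this gives
\begin{equation}\label{P-eq}
P^++P^--\nu=\frac12\bigl(n_1-|f^+-g^+|-|f^--g^-|\bigr)=\rho .
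\end{equation}

For $s\in[0,1)$ let $F(s)$ be the sum of all shifts of HN factors of $F$ that have phase $\theta+s$. Set $\chi_s=\chi(e,F(s))$.
Let $L=L^\pm$ and $P=P^\pm$. The jump of $K_{L,F}$ at $s\in(0,1)$ is the number of basis elements of weight $s$ minus the number of
bars ending at $s$. The latter is at most the number of basis elements of weight $1+s$. So this jump is at least $\chi_s$.
The jump at $0$ is $h=\dim\Hom(L,F(0))$.
Likewise, the jump of $K_{F,L\ot\om}$ at $1-s$ is at least $-\chi_s$, and its jump at $0$ is $h'=\dim\Hom(F(0),L\ot\om)$.
By Serre duality, $h+h'\ge\chi_0$.

Extend $P$ by zero outside $(0,1)$. Using the monotonicity of $f^\pm-P$ and $g^\pm-P$, and then the bounds for the jumps, we obtain for $0<y<1$
\begin{align*}
(K_{E,L}*K_{L,F})'(y)&\ge hP(y)+\sum_{0<s<1}\chi_s\,P(y-s),\\
(K_{F,L\ot\om}*K_{L\ot\om,E\ot\om})'(y)&\ge h'P(1-y)-\sum_{0<s<1}\chi_s\,P(2-y-s).
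\end{align*}
Multiply both right-hand sides by $\pi\sin\pi y$, integrate over $(0,1)$ and add.
For $s>0$ the first line gives the integral of $\pi\chi_sP(t)\sin\pi(t+s)$ over $(0,1-s)$, and the second line gives its integral over $(1-s,1)$.
So the total is at least
$$\pi\sum_{0\le s<1}\chi_s\int_0^1P(t)\sin\pi(t+s)\,dt .$$

By Serre duality $\Ext^*(F,E\ot\om)=0$, and clearly $Q_\sigma(F,E\ot\om)=Q_\sigma(E,F)$.
We apply Lemmas \ref{pos-lem} and \ref{product-lem} to the two pairs $(E,F)$ and $(F,E\ot\om)$.
On the interval $(1-\eta,1)$ we use only that $K\ge0$ and that the above right-hand sides are uniformly bounded.
For small $r$ we get
$$2Q_\sigma(E,F)\ge\pi\sum_l\sum_s\chi_{l,s}\int_0^1(P_l^++P_l^-)(t)\sin\pi(t+s)\,dt-C\eta,$$
where $C$ does not depend on $\eta$ or $r$.

On the other hand, $\chi(v,v')=\chi(v^\circ,v'^\circ)+\sum_l\chi(v,e_l)\chi(e_l,v')$. So Lemma \ref{count-lem}(ii) gives
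$$Q_\sigma(E,F)-Q^\circ_\sigma(E,F)=\frac\pi2\sum_l\sum_s\chi_{l,s}\int_0^1\nu_l(t)\sin\pi(t+s)\,dt .$$
By \eqref{P-eq} we conclude that
$$Q^\circ_\sigma(E,F)\ge\sum_l\sum_s\chi_{l,s}\,(a_l\cos\pi s+b_l\sin\pi s)-C\eta/2 .$$
The inner sum is $a_l\mu_l(F)+b_l\mu'_l(F)$, and $\eta$ is arbitrary.
\end{proof}

We will apply this inequality at points where $a_l\ge0$ and $b_l=0$. To find them, we set
$$c_l=\int_0^1\bigl((2n_0-n)_+-(2n_2-n)_+\bigr)\,dt,\qquad \Psi_l=b_l+c_l\cdot(-a_l)_+ .$$
By Lemma \ref{count-lem}(iii), $a_l$, $b_l$ and $\Psi_l$ are continuous functions on $U$. Note also that $|a_l|\le n$.

\begin{lem}\label{Psi-lem}
(i) If $\Psi_l=0$, then $a_l\ge0$ and $b_l=0$.

\noindent
(ii) If $\Theta$ is large enough, then $\Psi_l\ge0$ at all points of $U$ with $\theta_l=-\Theta$,
and $\Psi_l\le0$ at all points of $U$ with $\theta_l=\Theta$.
\end{lem}

\begin{proof}
(i) We omit the index $l$. It is enough to show that $a<0$ implies $\Psi\neq0$.
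If $n_0(t)\le n/2$ and $n_2(t)\le n/2$, then $|n_0-n_2|\le n_1$, and so $\rho(t)\ge0$.
Hence, if $a<0$, then $n_0$ or $n_2$ exceeds $n/2$ on some interval.
These two cases exclude each other, because $n_0(t)+n_2(t')\le n$ for all $t,t'$.

In the first case $c>0$, and there is $t_0\in[0,1)$ such that $\rho\ge0$ on $(0,t_0)$,
while $\rho=n/2-n_0$ is negative and nonincreasing on $(t_0,1)$.
If $t_0\le1/2$, then the values of $\rho$ on $(0,1/2)$ are at least its values on $(1/2,1)$, so $b\ge0$.
If $t_0>1/2$, then
$$b\sin\pi t_0-a\cos\pi t_0=\frac\pi2\int_0^1\rho(t)\sin\pi(t_0-t)\,dt\ge0,$$
and again $b\ge0$. Thus, $\Psi>0$. The second case is obtained by the substitution $t\mapsto1-t$, and gives $\Psi<0$.

(ii) Let $\Ext^j(E,L_l^\pm)=0$ for $|j|>j_0$. Since $E$ is controlled, the phases of its heavy factors are bounded on $U$.
Suppose $\theta_l=-\Theta$, with $\Theta$ large. Then $\Ext^j(A,L_l^\pm)=0$ for all heavy factors $A$ and all $j\le j_0+1$,
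since these groups have negative weight. So in these degrees only the light factors contribute.

Let $d_j$ be the number of stable factors of $E$ of the form $L_l^\pm[j]$. In the two complexes $C(E,L_l^\pm)$ taken together,
they give $d_j$ basis elements of degree $j$ and weight $0$, and $d_j$ basis elements of degree $j+2$ and weight $2$.
In particular, all survivors have weight $0$ or $2$. So $n_1=0$, the function $\rho_l$ is constant, and $b_l=0$.
Let $q$ be the number of generators $a$ of degree at most $j_0$ with $Da\neq0$. Then
$$n_0=\sum_{j\le j_0}d_j-q,\qquad n_2=\sum_{j+2\le j_0+1}d_j-q .$$
Hence $n_0\ge n_2$, so $c_l\ge0$ and $\Psi_l\ge0$.
For $\theta_l=\Theta$ the same count in degrees at least $-j_0-1$ gives $b_l=0$ and $n_2\ge n_0$.
\end{proof}

\section{Minimizing the mass}\label{proof-sec}

\subsection{Proof of Theorem \ref{orth-thm}}

Let $\mathsf m$ be the infimum of $m_\sigma(F)$ over all $\sigma\in\Sigma$ with normalized central charge.

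\medskip
\noindent
{\it Step 1. The choice of $Z_*$ and $U$.}
Take a minimizing sequence. Since $m_\sigma(F)\ge\sum_j|Z(F_j)|$, its central charges are bounded on a fixed negative definite plane.
A vector of square $-1$ is bounded in terms of its projection to this plane. So a subsequence of the central charges converges to a
normalized $Z_*\in\Omega^+$. We use the notation of Section \ref{light-subsec} for this $Z_*$.

The two vectors representing $Z_u$ have Gram matrix $-1+O(|u|^2)$.
So $Z_u$ is made normalized by an element $1+O(|u|^2)$ of $\GL_2^+(\R)$. Therefore,
\begin{equation}\label{min-eq}
m_\sigma(F)\ge\mathsf m-O(|u|^2)
\end{equation}
for every $\sigma\in\Sigma$ over $Z_u$.

Every central charge close to $Z_*$ has the form $gZ_u$, with $g\in\GL_2^+(\R)$ close to $1$ and $u$ small.
Thus, there is a sequence of points of $\Sigma$ over $Z_u$, with $u\to0$, along which $m_\sigma(F)\to\mathsf m$.
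By \eqref{heavy-eq}, $(1-C_0|u|)\,m_*(F)\le m_\sigma(F)$. Only finitely many values of $m_*$ are possible in any bounded interval.
Hence $m_*(F)\le\mathsf m$ at all but finitely many points of the sequence.
We take $\eps\le\eps(\mathsf m)$ and let $U$ be a component containing such a point $\sigma_1$, lying over $Z_{u_1}$.
By Lemma \ref{type-lem}, $F$ is controlled.

We can also arrange that $E$ is controlled. Let $\sigma_t\in U$, for $0<t\le1$, be the path over $Z_{tu_1}$ ending at $\sigma_1$.
Apply Lemma \ref{convex-lem} to $E$, with $\sigma=\sigma_t$ and $\sigma'=\sigma_1$.
The light factors contribute nonnegative terms, and by \eqref{heavy-eq} a heavy factor $A$ contributes at least $|Z_*(A)|/2$.
So $m_*(E)\le M:=2m_{\sigma_1}(E)$ at every $\sigma_t$.
We decrease $\eps$ so that $\eps\le\eps(M)$, and replace $U$ by the component containing $\sigma_t$ for small $t$.
Now both $E$ and $F$ are controlled.

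We will show that $E$ has no heavy factors. By Lemma \ref{light-lem}, this proves the theorem. Assume that it has one.

\medskip
\noindent
{\it Step 2. The limit of $Q^\circ_\sigma(E,F)$ is negative.}
For a heavy factor $B$ of $F$ we have
$$|Z_u(B)|=|Z_*(B)|+\Re\bigl(e^{-i\pi\phi_*(B)}\chi(u,B)\bigr)+O(|u|^2).$$
Fix $u^\circ$ and $\theta$, and let $r\to0$. By Lemma \ref{bound-lem}, the total mass of the light factors tends to $0$.
So \eqref{min-eq} gives
$$m_*(F)+\Re\chi\bigl(u^\circ,w_*(F)\bigr)\ge\mathsf m-O(|u^\circ|^2).$$
Since $m_*(F)\le\mathsf m$, it follows that $m_*(F)=\mathsf m$ and that $w_*(F)$ is orthogonal to all $u^\circ$.
By its definition $w_*(F)$ is also orthogonal to the $e_l$. Thus, it is orthogonal to $\ker Z_*$.

As $u\to0$, the number $Q^\circ_\sigma(E,F)$ tends to $Q_*=\Re\chi\bigl(\overline{w_*(E)},w_*(F)\bigr)$,
where $\chi$ is extended $\C$-bilinearly. By what we just proved, the first term of \eqref{hodge-eq} contributes nothing to $Q_*$. Hence
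$$Q_*=-\sum_{A,B}|Z_*(A)|\,|Z_*(B)|\cos^2\pi\bigl(\phi_*(B)-\phi_*(A)\bigr),$$
the sum over the heavy factors of $E$ and $F$.
The map $Z_*$ is injective on every negative definite plane, so the numbers $Z_*(F_j)$ span $\C$ over $\R$.
Therefore the limit phases $\phi_*(B)$ are not all congruent modulo $\Z$, and $Q_*<0$.

\medskip
\noindent
{\it Step 3. The limit of $Q^\circ_\sigma(E,F)$ is nonnegative.}
If $k=0$ this follows from Lemma \ref{pos-lem}. Otherwise, choose $\Theta$ as in Lemma \ref{Psi-lem}(ii), and let $R$ be a bound for all $|a_l|$.
Let $\tau>0$ be small. For
$$(\theta,z)\in[-\Theta,\Theta]^k\times[0,R]^k$$
consider the point of $U$ with phases $\theta$, with $u^\circ=0$, and with $r_l=\tau(z_l+\tau)$.
We define a continuous map of this box to itself. It replaces $z_l$ by $(a_l)_+$, and $\theta_l$ by the point of $[-\Theta,\Theta]$ nearest to $\theta_l+\Psi_l$.
By Brouwer's theorem it has a fixed point. By Lemma \ref{Psi-lem}(ii), all $\Psi_l$ vanish there.
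So, by Lemma \ref{Psi-lem}(i), we get a point $\sigma\in U$ with
$$a_l\ge0,\qquad b_l=0,\qquad r_l=\tau(a_l+\tau)\qquad\text{for all } l.$$

At this point, summing over all stable factors $B$ of $F$, we have
$$m_\sigma(F)=\sum_B\Re\bigl(e^{-i\pi\phi(B)}Z_*(B)\bigr)+\sum_lr_l\mu_l(F)\le\mathsf m+\sum_lr_l\mu_l(F).$$
Comparing with \eqref{min-eq}, we get $\sum_lr_l\mu_l(F)\ge-O(\tau^2)$.
By Lemma \ref{bound-lem} the $\mu_l(F)$ are bounded, so
$$\sum_la_l\mu_l(F)\ge-O(\tau).$$
Now Proposition \ref{refined-prop} gives $Q^\circ_\sigma(E,F)\ge-o(1)$ as $\tau\to0$.
Thus $Q_*\ge0$, which contradicts Step 2. \qed

\subsection{Proof of Theorem \ref{main-thm}}

For an admissible subcategory $\cA\subset D^b(Y)$ let $N(\cA)\subset N$ be the subgroup of classes of its objects.
Since $\chi$ is symmetric, a semiorthogonal decomposition of $D^b(Y)$ gives an orthogonal decomposition of $N$.
The {\it index} of $\cA$ is the number of negative squares of $\chi$ on $N(\cA)$.

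\begin{lem}\label{index-lem}
The index of an admissible subcategory is $0$ or $2$.
\end{lem}

\begin{proof}
The functor $p^*$ is spherical. Its cotwist is the tensor product with $\om$, which is a shift of the Serre functor.
By a result of Addington \cite{Add}, the restriction to an admissible subcategory of a spherical functor whose cotwist
is a shift of the Serre functor is again spherical.
Let $P:D^b(Y)\to\cA$ be the right adjoint to the inclusion; it is given by a kernel \cite[Thm.\ 7.1]{Kuz-bc}.
It follows that the cone $T$ of the counit $p^*Pp_*\to\operatorname{Id}$ is an autoequivalence of $D^b(X)$.

On $N$ the functor $P$ acts as the orthogonal projection to $N(\cA)$, and $p_*p^*$ acts as $2$.
So $T$ acts on the Mukai lattice $H^*(X,\R)$ as $-1$ on $p^*N(\cA)_\R$ and as $+1$ on the orthogonal complement.
The number of positive squares of the Mukai form on $p^*N(\cA)_\R$ is the index of $\cA$.
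By the main theorem of \cite{HMS}, autoequivalences of $D^b(X)$ preserve the orientation of the maximal positive
subspaces of $H^*(X,\R)$. Hence the index is even.
\end{proof}

For an exceptional object $L$ let $\cN(L)$ be the triangulated subcategory generated by $L^+=L$ and $L^-=L\ot\om$.
Since $\Ext^*(L^\pm,L^\mp)=\C[-2]$, it has a bounded t-structure whose heart consists of the direct sums of copies of $L^+$ and $L^-$.
In particular, it is closed under direct summands.

\begin{lem}\label{N-lem}
The only nonzero admissible subcategories of $D^b(Y)$ contained in $\cN(L)$ are $\langle L^+\rangle$ and $\langle L^-\rangle$.
\end{lem}

\begin{proof}
The cohomology objects of $G\in\cN(L)$ have the form $H^j=(V_j^+\ot L^+)\oplus(V_j^-\ot L^-)$.
The connecting morphisms $H^j\to H^{j-1}[2]$ are linear maps $\xi:V_j^\pm\to V_{j-1}^\mp$.
Thus $V(G)=\bigoplus V_j^\pm$ is a graded $\C[\xi]$-module with an extra $\Z/2$-grading, for which $\xi$ is odd.
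If $\xi=0$, then $G$ is the direct sum of its shifted cohomology objects, and we call $G$ {\it split}.

The spectral sequence
$$\bigoplus_j\Ext^a\bigl(H^j(G),H^{j+b}(G')\bigr)\Rightarrow\Ext^{a+b}(G,G')$$
has only the columns $a=0$ and $a=2$, and its differential is the graded commutator with $\xi$.
So $\Ext^*(G,G')\neq0$ as soon as there is a nonzero homogeneous homomorphism $V(G)\to V(G')$ that preserves the $\Z/2$-grading.
Suppose that neither $G$ nor $G'$ is split. Then $V(G)$ has a quotient, and $V(G')$ has a submodule, of the form $\C[\xi]/(\xi^2)$, up to
shifts of the gradings. One of the two maps $1$ and $\xi$ between these modules preserves the $\Z/2$-grading. Hence $\Ext^*(G,G')\neq0$.

Let $\cA\subset\cN(L)$ be nonzero and admissible in $D^b(Y)$. Then $\cN(L)=\langle\cA',\cA\rangle$, where $\cA'=\cA^\perp\cap\cN(L)$.
By the above, one of $\cA$, $\cA'$ consists of split objects. It cannot contain both $L^+$ and $L^-$, since the cone of a nonzero map
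$L^+\to L^-[2]$ is not split. So it is $0$, $\langle L^+\rangle$ or $\langle L^-\rangle$.
If this subcategory is $\cA$, we are done.
If it is $\cA'$, then $\cN(L)$ is admissible in $D^b(Y)$. Being preserved by the Serre functor, $\cN(L)$ is then a direct factor of $D^b(Y)$.
This is impossible, because $Y$ is connected and the classes of $\cN(L)$ span a subgroup of rank $1$ in $N$.
\end{proof}

We can now prove Theorem \ref{main-thm}. Suppose first that $\cA$ has index $0$. Then $\cB=\cA^\perp$ has index $2$.
Choose objects $F_j\in\cB$ whose classes span $N(\cB)$. Let $E$ be the projection to $\cA$ of a classical generator of $D^b(Y)$,
so that $E$ generates $\cA$ as a thick subcategory.
By Theorem \ref{orth-thm}, there is an orthogonal exceptional collection $L_1,\ldots,L_k$ such that
$$\cA\subset\cN(L_1)\oplus\ldots\oplus\cN(L_k).$$
The summands are mutually orthogonal by Serre duality. So $\cA$ is the direct sum of the subcategories $\cA\cap\cN(L_l)$, and each of them is admissible.
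By Lemma \ref{N-lem}, $\cA$ is generated by an orthogonal exceptional collection. Its length is at most $10$, by the signature of $N$.

If $\cA$ has nonzero index, then ${}^\perp\cA$ has index $0$ by Lemma \ref{index-lem}.
We apply the first case to ${}^\perp\cA$ and use that $\cA=({}^\perp\cA)^\perp$. \qed

\subsection{Proof of Corollary \ref{main-cor}}

By Theorem \ref{main-thm}, a nonzero admissible subcategory either has index $0$ and is generated by a nonempty orthogonal exceptional collection,
or has index $2$. In both cases $N(\cA)\neq0$, which proves (i).

The subcategory generated by an exceptional collection has index $0$. So it is $\langle L_1,\ldots,L_k\rangle$ with orthogonal $L_l$,
and its only exceptional objects are the shifts of the $L_l$. This proves (ii).

In a semiorthogonal decomposition one component has index $2$, and hence rank at least $2$. Since $N$ has rank $12$, we get (iii).

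For (iv), let $\mathbb H$ be the even unimodular lattice of signature $(1,1)$. The classification of odd indefinite unimodular lattices gives
$$N\simeq\langle1\rangle^{\oplus10}\oplus\langle-1\rangle^{\oplus2}\simeq\langle1\rangle^{\oplus8}\oplus\mathbb H^{\oplus2}.$$
For each of these decompositions choose a normalized $Z_*\in\Omega^+$ vanishing on the first summand.
Lemma \ref{light-lem} gives an orthogonal exceptional collection, of length $10$ or $8$, whose classes span this summand.
The second summand contains no roots, so the orthogonal to the collection contains no exceptional objects.
In a nontrivial semiorthogonal decomposition of this orthogonal, one component would have index $0$ by Lemma \ref{index-lem},
and so it would contain an exceptional object. Hence the orthogonal is indecomposable. \qed

\section{APPENDIX: Spherical classes on the K3 cover}

We prove Lemma \ref{lattice-lem}. Write $\delta=(r,\lambda,s)$ and set $D=p_*\lambda$, so that $\lambda+\iota^*\lambda=p^*D$.
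Squaring this equality gives $\lambda\cdot\iota^*\lambda=D^2-\lambda^2$. Hence $(\delta,\iota^*\delta)=\lambda\cdot\iota^*\lambda-2rs$ is even.

Suppose that $(\delta,\iota^*\delta)=0$. Then $(\lambda-\iota^*\lambda)^2=(\delta-\iota^*\delta)^2=-4$, and therefore
\begin{equation}\label{D-eq}
4\lambda^2=2D^2-4 .
\end{equation}
Since $\lambda^2$ is even, $D^2\equiv2\bmod4$.

We claim that $D$ is congruent modulo $2\Num(Y)$ to a class of square $-2$.
Write $D=(a,b,x)$ in $\Num(Y)=\mathbb H\oplus E_8(-1)$, so that $D^2=2ab+x^2$.
If $a$ is odd, take the class $(1,-1-x^2/2,x)$. The case of odd $b$ is symmetric.
If $a$ and $b$ are even, then $x^2\equiv2\bmod4$. Every class in $E_8/2E_8$ has a representative of norm $0$, $2$ or $4$,
so $x$ is congruent to a vector of square $-2$. This proves the claim.

Adding a class $p^*D'$ to $\lambda$ adds $2D'$ to $D$ and does not change $\lambda-\iota^*\lambda$.
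So we can assume that $D^2=-2$ and that \eqref{D-eq} still holds. Then $\lambda^2=-2$, and one of $\pm\lambda$ is effective by Riemann--Roch.
Its push-forward is an effective divisor of negative square on $Y$. Some component of this divisor has negative square, and by adjunction it is a smooth rational curve.
This contradicts the assumption that $Y$ is unnodal, and proves the first assertion.

Now let $\delta$ and $\iota^*\delta$ lie in a negative definite subspace. Their product is even and nonzero, so the
Cauchy--Schwarz inequality gives $\iota^*\delta=\pm\delta$.
If $\iota^*\delta=-\delta$, then $\delta=(0,\lambda,0)$, where $\lambda^2=-2$ and $\lambda$ is orthogonal to an ample class pulled back from $Y$.
This is impossible, as one of $\pm\lambda$ is effective. So $\lambda$ is invariant, and $\lambda=p^*c$.
Then $\delta^2=-2$ reads $rs-c^2=1$. Hence $r$ and $s$ are odd, and $\delta=p^*e$ for the root $e=(r,c,s/2)$. \qed

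\end{document}
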